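\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Cay}{\operatorname{Cay}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Prob}{\mathbb P}

\title[Obstructions to embedding in countable groups]{Obstructions to embedding vertex-transitive graphs in countable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a connected, locally finite, vertex-transitive graph that does not coarsely embed into any finitely generated group and is not a subgraph of any locally finite Cayley graph.
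This strengthens, from quasi-isometries to arbitrary coarse embeddings, the negative answer of Eskin, Fisher and Whyte to a question of Woess.
The graph is a model for a compactly presented unimodular locally compact group, and the obstruction persists in measured group theory: this group is not a measure subgroup of any countable group.
Consequently, it is not a closed subgroup of any locally compact second countable group that has a lattice.

A counting argument shows that random graphs have no nondegenerate Lipschitz maps to much smaller graphs of bounded degree.
Using graphical small cancellation and central extensions, we place cyclic covers of these graphs in a coset graph, in such a way that an embedding into a group would produce one of the forbidden maps.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Woess asked whether every connected, locally finite, vertex-transitive graph is quasi-isometric to a Cayley graph \cite{Woess}.
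Diestel and Leader proposed counterexamples \cite{DL}, and Eskin, Fisher and Whyte proved that they are counterexamples \cite{EFW}.
A Diestel--Leader graph still embeds into a product of two regular trees, and hence into a Cayley graph.
This leaves the possibility that the geometry of every vertex-transitive graph can be found \emph{inside} some finitely generated group.

In the opposite direction, Tucker-Drob recently showed that no vertex-transitive graph of finite degree, and no locally compact second countable group, coarsely contains all finitely generated groups \cite{TD}.
His obstruction is an exponential bound on the number of finite graphs that fit into a given target; a related count was used by Bonnet, Geniet, Tessera and Thomass\'e \cite{BGTT}.
That bound holds for Cayley graphs and for vertex-transitive graphs alike, so it cannot tell them apart.

We find an obstruction that can.
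Recall that a map between graphs is \emph{regular} if it is Lipschitz and its fibers have bounded cardinality \cite{BST}.
Subgraph inclusions are regular, and so are coarse embeddings of connected bounded-degree graphs.

\begin{theorem}\label{thm:coarse}
There is a connected, locally finite, vertex-transitive graph $\Lambda$ that admits no regular map into any locally finite Cayley graph.
In particular, $\Lambda$ does not coarsely embed into any finitely generated group, and it is not a subgraph of any locally finite Cayley graph.

One can take $\Lambda$ to be unimodular, and to be a coset graph $\Gamma/Z$, where $\Gamma$ is finitely presented and $Z\cong\Z^2$ is a commensurated subgroup.
\end{theorem}

The same graph has no embedding in the measured sense either.
Here neither a Lipschitz bound nor an integrability condition is needed; see Definition~\ref{def:random}.

\begin{theorem}\label{thm:measured}
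The pair $(\Gamma,\Lambda)$ in Theorem~\ref{thm:coarse} can be chosen so that there is no $\Gamma$-invariant random map with finite fibers from $\Lambda$ to any countable group.
\end{theorem}

Both theorems can be read as statements about the closure of $\Gamma$ in $\Aut(\Lambda)$.
Countable groups and locally compact second countable groups are equipped with proper left-invariant compatible metrics.
We call a unimodular group $L$ a \emph{measure subgroup} of a countable group $G$ if $G$ and $L$ have commuting measure-preserving Borel actions on a standard $\sigma$-finite measure space $\Omega$ with the following two properties.
The action of $G$ has a fundamental domain of finite positive measure, and $\Omega$ is isomorphic as an $L$-space to the product of a $\sigma$-finite measure space with $(L,\mathrm{Haar})$.
Every measure equivalence coupling has these properties.

\begin{corollary}\label{cor:group}
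There is a compactly presented, unimodular, totally disconnected, locally compact second countable group $L$ such that:
\begin{enumerate}[label=(\alph*)]
\item $L$ does not coarsely embed into any countable group;
\item $L$ is not a measure subgroup of any countable group.
\end{enumerate}
\end{corollary}

Unimodular groups without lattices are plentiful, and some are even simple \cite{BCGM}.
For our example, passing to a larger group never helps.

\begin{corollary}\label{cor:lattice}
The group $L$ is not isomorphic to a closed subgroup of any locally compact second countable group that contains a lattice.
\end{corollary}

The corollaries are deduced in Section~\ref{sec:consequences}.
We know of no earlier example of a compactly generated group satisfying (a), or of a compactly generated unimodular group satisfying (b).
A precursor of (b), for a single equivalence relation, is Hjorth's measure-preserving relation that is not essentially free on any conull set \cite{Hjorth}.

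Here is an outline of the argument.
Let $Y$ be a very large random regular graph.
We construct an $m$-fold cyclic cover $Y[m]\to Y$ such that every $1$-Lipschitz map from $Y[m]$ to a small graph of degree less than $D$ identifies many points of some fiber, provided that $m$ is large in terms of $D$ (Proposition~\ref{prop:cover}).
Suppose that $Y[m]$ and $Y$ both sit in $\Lambda$, with each vertex $v$ of the cover not too far from its projection $r$.
If $f$ embeds $\Lambda$ into a group, then
\[
        v\longmapsto f(r)^{-1}f(v)
\]
takes its values in a small set and is almost injective on fibers.
Along an edge, it is multiplied on the left and on the right by short elements.
It is therefore a map of the forbidden kind.
No such map exists in $\Lambda$ itself, where the position of $v$ relative to $r$ is only defined up to a vertex stabilizer.

To place the covers in a vertex-transitive graph, we follow the scheme of \cite{TD} and give a sequence of graphs $Y$ a small-cancellation labeling (Lemma~\ref{lem:labeling}).
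The covers are then realized in a central extension (Proposition~\ref{prop:central}), and a stable letter that expands the center collapses each cover onto its base.
A group with property (T) supplies the uniformity needed for Theorem~\ref{thm:measured}.

\section{Preliminaries}

A map between graphs is \emph{$1$-Lipschitz} if it sends the endpoints of each edge to equal or adjacent vertices.
The permutation graphs of Section~\ref{sec:obstruction} may have loops and multiple edges, and a loop contributes $2$ to the degree.
All other graphs are simple.
A group with a finite or computable list of generators is \emph{recursively presented} if its set of trivial words is recursively enumerable.
Computability is used in this paper only to make $\Gamma$ finitely presented.

\subsection{Regular maps and random maps}

For a map $f$ from a set $V$ to a group $G$, we call the elements $f(u)^{-1}f(v)$ the \emph{increments} of $f$.
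Suppose that $V$ is the vertex set of a connected graph, that the increments along edges lie in a finite set $T$, and that the fibers of $f$ have bounded size.
Then a left translate of $f$ is a regular map into $\Cay(\langle T\rangle,T)$.
Every coarse embedding of a connected bounded-degree graph into a countable group satisfies these conditions; compare \cite[Lemma~2.3]{TD}.

\begin{definition}\label{def:random}
Let $V$ be a countable set and $G$ a countable group.
A \emph{random map} from $V$ to $G$ is a Borel probability measure on the space of maps $V\to G$ modulo left multiplication by $G$.
It has \emph{finite fibers} if almost every map is finite-to-one.
If a group $\Gamma$ acts on $V$, the random map is \emph{$\Gamma$-invariant} if the measure is preserved by precomposition with the elements of $\Gamma$.
\end{definition}

The space in this definition can be identified with the standard Borel space of maps sending a fixed point of $V$ to $1$.
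The increments, and the partition of $V$ into fibers, are well defined on it.

\subsection{Coset graphs}

Let $\Gamma$ be a group with a finite symmetric generating set $\Sigma$.
Let $Z\leq\Gamma$ be \emph{commensurated}, meaning that $Z\cap\gamma Z\gamma^{-1}$ has finite index in $Z$ for every $\gamma\in\Gamma$.
The \emph{coset graph} $\Lambda$ has vertex set $\Gamma/Z$, and distinct cosets $\gamma Z$ and $\gamma'Z$ are adjacent when $\gamma^{-1}\gamma'\in Z\Sigma Z$.
It is connected and locally finite, and $\Gamma$ acts transitively on its vertices.

Let $L$ be the closure of the image of $\Gamma$ in $\Aut(\Lambda)$.
This is a totally disconnected, locally compact second countable group, and it is coarsely equivalent to $\Lambda$; see \cite{CH}.
The stabilizer $U$ of the vertex $Z$ is compact and open, and it is the closure of the image of $Z$.
We call a graph \emph{unimodular} if it has a closed, vertex-transitive, unimodular group of automorphisms.

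\begin{lemma}\label{lem:coset}
In this situation, the following hold.
\begin{enumerate}[label=(\alph*)]
\item If $[Z:Z\cap\gamma Z\gamma^{-1}]=[Z:Z\cap\gamma^{-1}Z\gamma]$ for all $\gamma$ in some generating set of $\Gamma$, then $L$ is unimodular.
\item If $\Gamma$ is finitely presented and $\Sigma$ contains a generating set of $Z$, then $L$ is compactly presented.
\end{enumerate}
\end{lemma}

\begin{proof}
The two indices in (a) are the sizes of the $U$-orbits of $\gamma Z$ and $\gamma^{-1}Z$.
Their ratio is the value of the modular function at $\gamma$ or $\gamma^{-1}$.
So the modular function is trivial on a dense subgroup of $L$.

In (b), each coset of $Z$ is connected in $\Cay(\Gamma,\Sigma)$, and each edge of $\Lambda$ is the image of an edge of $\Cay(\Gamma,\Sigma)$.
Hence every closed path in $\Lambda$ is the image of a closed path in $\Cay(\Gamma,\Sigma)$, and a van Kampen diagram decomposes it into closed paths of bounded length.
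Thus $\Lambda$ is coarsely simply connected, which is equivalent to compact presentability of $L$ \cite[Proposition~8.A.3]{CH}.
\end{proof}

\section{Obstruction graphs via cyclic covers}\label{sec:obstruction}

\subsection{Counting maps to small graphs}

A \emph{permutation graph} $Y$ on $n$ vertices is given by permutations $\pi_1,\dots,\pi_{40}$ of $[n]=\{1,\dots,n\}$.
Its vertex set is $[n]$, and for each $x$ and $i$ it has an edge $(x,i)$ directed from $x$ to $\pi_i(x)$.
Thus $Y$ is $80$-regular and has $40n$ edges.
For an integer $D\geq1$, put
\[
        \beta(D)\coloneqq(2D+2)^{160}.
\]

\begin{definition}
A permutation graph $Y$ on $n$ vertices is \emph{$q$-rigid} if the following holds.
Whenever $X$ is a subgraph of $Y$ of minimum degree at least $3$, $Q$ is a graph with at most $q$ vertices and all degrees less than $D$, and $h:X\to Q$ is $1$-Lipschitz, we have
\begin{equation}\label{eq:rigid}
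        \prod_{x\in V(X)}\frac{n}{|h^{-1}(h(x))|}\leq\beta(D)^n .
\end{equation}
\end{definition}

Inequality \eqref{eq:rigid} bounds the entropy of $h$ in terms of $D$ alone, independently of $q$.
It suffices to check it for $D\leq q$.
The next lemma is a form of the edge--vertex entropy inequality for random regular graphs; see \cite{Bowen,BS}.

\begin{lemma}\label{lem:rigid}
Fix $q$, and let $\pi_1,\dots,\pi_{40}$ be independent uniformly random permutations of $[n]$.
Then $Y$ is $q$-rigid with probability tending to $1$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Fix $Q$ and $D\leq q$, and fix nonnegative integers $(n_u)_{u\in V(Q)}$ with sum at most $n$ such that
\[
        \Pi\coloneqq\prod_{u:\,n_u>0}(n/n_u)^{n_u}>\beta(D)^n .
\]
We count the tuples $(\pi_i)$ for which there are $X$ and $h$ as above with $|h^{-1}(u)|=n_u$ for all $u$.

There are at most $2^n$ choices for $V(X)$.
By the usual bound on multinomial coefficients, there are then at most $\Pi$ choices for $h$.
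Next consider the $80n$ half-edges, indexed by a vertex, an index $i$, and a direction.
For each of them, record the symbol $*$ if its edge is not in $X$, and otherwise record the value of $h$ at the other end of the edge.
Given $h$, there are at most $(D+1)^{80n}$ possible records.

The record assigns a type to each half-edge.
The type is either $*$ or the pair $(u,v)$ of values of $h$ at the initial and terminal vertices of the edge.
The permutation $\pi_i$ matches the outgoing half-edges of index $i$ and type $t$ with the incoming ones.
If there are $b_{i,t}$ of each, the number of tuples compatible with $h$ and the record is at most $\prod_{i,t}b_{i,t}!\leq\prod_{i,t}b_{i,t}^{\,b_{i,t}}$.
We have $b_{i,*}\leq n$ and $b_{i,(u,v)}\leq\sqrt{n_un_v}$.
So this number is at most
\[
        n^{40n}\prod_{x\in V(X)}\Bigl(\frac{n_{h(x)}}{n}\Bigr)^{\deg_X(x)/2}
        \leq n^{40n}\,\Pi^{-3/2}.
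\]
There are $(n!)^{40}\geq n^{40n}e^{-40n}$ tuples in all.
The probability of the event under consideration is therefore at most
\[
        2^n(D+1)^{80n}e^{40n}\,\Pi^{-1/2}
        \leq\bigl(2e^{40}/2^{80}\bigr)^n\leq e^{-n}.
\]
Finally, there are at most $q^22^{q^2}(n+1)^q$ choices for $Q$, $D$ and $(n_u)$.
\end{proof}

\subsection{A cover with two families of sheets}

For a permutation graph $Y$, define an integer weight on its edges by
\[
        \omega(x,i)\coloneqq
        \begin{cases}
        0&\text{if }i\leq20,\\
        \pi_i(x)-x&\text{if }i>20.
        \end{cases}
\]
We extend $\omega$ additively to paths, with a minus sign for edges traversed backwards.
For a divisor $m$ of $n$, let $Y[m]$ be the cover of $Y$ with vertex set $[n]\times\Z/m\Z$ in which an edge $e$ from $x$ to $y$ lifts to edges from $(x,a)$ to $(y,a+\omega(e))$.

The lifts of the edges with $i\leq20$ preserve $a$.
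They form $m$ subgraphs, one for each value of $a$, which we call the \emph{sheets of the first kind}.
The lifts of the edges with $i>20$ preserve $a-x$, and form $m$ \emph{sheets of the second kind}.
Each sheet projects isomorphically onto a $40$-regular spanning subgraph of $Y$.
Two sheets of different kinds have exactly $n/m$ common vertices.

\begin{proposition}[Obstruction to separating the fibers of the cover]\label{prop:cover}
Let $Y$ be a $q$-rigid permutation graph on $n$ vertices, and let $m$ divide $n$.
Let $W$ be a subgraph of $Y[m]$ that contains all but at most $2nm$ of its edges.
Let $Q$ be a graph with at most $q$ vertices and all degrees less than $D$, and let $h:W\to Q$ be $1$-Lipschitz.
Then, for some $x\in[n]$, there are at least
\[
        \frac{m}{3\beta(D)^{20}}
\]
vertices of $W$ of the form $(x,a)$ at which $h$ takes the same value.
\end{proposition}

\begin{proof}
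Put $K\coloneqq\beta(D)^{10}$.
For a sheet $\sigma$, let $X_\sigma$ be obtained from $W\cap\sigma$ by repeatedly deleting vertices of degree at most $2$.
This process deletes at most $2n$ edges.
Call a vertex $u$ of $Q$ \emph{popular for $\sigma$} if $h$ takes the value $u$ on at least $n/K$ vertices of $X_\sigma$.
At most $K$ values are popular for $\sigma$.
Each vertex of $X_\sigma$ with an unpopular value contributes a factor greater than $K$ to \eqref{eq:rigid}, so there are at most $n/10$ such vertices.

Fix one of the two kinds of sheet.
The graphs $X_\sigma$ of this kind have at least $20nm-2nm-2nm=16nm$ edges in total.
Their degrees are at most $40$, so they have at least $0.8\,nm$ vertices.
Hence at least $0.7\,nm$ vertices of $W$ have a value that is popular for their sheet of this kind.
It follows that at least $0.4\,nm$ vertices have a value that is popular for both of their sheets.

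Some sheet $\sigma'$ of the second kind contains at least $0.4\,n$ of these vertices.
Since $\sigma'$ meets each sheet of the first kind in $n/m$ vertices, at least $0.4\,m$ sheets of the first kind share a popular value with $\sigma'$.
So a single value $u$ is popular for at least $0.4\,m/K$ sheets of the first kind, and $|h^{-1}(u)|\geq0.4\,nm/K^2$.
The proposition follows by averaging over $x\in[n]$.
\end{proof}

\section{A labeling lemma after Gromov and Osajda}

Fix the alphabet $S\coloneqq[40]\times[2^{300}]$.
A \emph{labeling} of a graph with directed edges assigns a letter of $S$ to each edge.
A path $p$ then reads a word $\ell(p)$ in $S^{\pm1}$, with inverse letters for edges traversed backwards.
The labeling is \emph{reduced} if nonbacktracking paths read reduced words.

Random small-cancellation labelings go back to Gromov \cite{Gromov}, and Osajda \cite{Osajda} showed how to label an entire sequence of high-girth graphs; see also \cite[Section~4]{TD}.
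Proposition~\ref{prop:cover} allows us to discard a small proportion of the edges, so a first-moment argument is enough here.

\begin{lemma}[Labeling lemma]\label{lem:labeling}
There is a computable sequence $(k_q,Y_q,\Theta_q)_{q\geq1}$ with the following properties.
The integers $k_q$ satisfy $1\leq k_1<k_2<\cdots$, the graph $Y_q$ is a $q$-rigid permutation graph on $n_q\coloneqq2^{40k_q}$ vertices, and $\Theta_q$ is a spanning subgraph of $Y_q$ with a reduced labeling by $S$.
Moreover:
\begin{enumerate}[label=(\alph*)]
\item $\Theta_q$ omits at most $n_q/2$ edges of $Y_q$ and has no cycle of length at most $6k_q$;
\item a word of length $k_q$ read along a nonbacktracking path in $\Theta_q$ is not read along any other nonbacktracking path in $\Theta\coloneqq\bigsqcup_i\Theta_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that the first $q-1$ terms have been chosen.
Let $k$ be large, and put $n=2^{40k}$ and $l=6k$.
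Choose a permutation graph $Y$ on $n$ vertices at random.
Follow a fixed reduced word of length $l$ in the $\pi_i^{\pm1}$ from a fixed vertex, revealing the permutations as they are needed.
Until a vertex is repeated, each step is uniformly distributed among at least $n-l$ vertices.
So a repetition occurs with probability at most $l^2/(n-l)$.
The expected number of edges on cycles of length at most $l$ is therefore at most $n\,80^l\,l^3/(n-l)$, which is $o(n)$ because $80^6<2^{38}$.
By Lemma~\ref{lem:rigid} and Markov's inequality, for large $k$ we can fix a $q$-rigid $Y$ with at most $n/4$ such edges.
Delete them.
In the remaining graph, for $t\leq k$, there are at most $2^{7t}n$ nonbacktracking paths of length $t$, and all of them are simple.

Label each edge $(x,i)$ by $(i,c)$, where the colors $c\in[2^{300}]$ are independent and uniform.
This labeling is reduced.
Consider two distinct nonbacktracking paths of length $k$ that follow the same word in the $\pi_i^{\pm1}$.
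Their $t$-th edges are distinct for every $t$, since the $\pi_i$ are bijections.
For the paths to have the same label, $k$ pairs of edges must have equal colors.
Each edge belongs to at most two of these pairs, so at least $k/3$ of the pairs are mutually disjoint.
There are at most $2^{94k}$ pairs of paths.
Hence the probability that some word of length $k$ is read twice is at most $2^{94k}2^{-100k}<1/2$.

For $i<q$, at most $2^{47k_i}$ reduced words of length $k_i$ are read in $\Theta_i$.
The expected number of edges that lie on a path reading such a word, for some $i<q$, is at most
\[
        \sum_{i<q}k_i\,2^{7k_i}n\cdot2^{47k_i}\,2^{-300k_i}\leq n/8 .
\]
So there is a coloring for which no word of length $k$ is read twice and at most $n/4$ edges lie on such paths.
Delete these edges as well, call the result $\Theta_q$, and put $Y_q=Y$ and $k_q=k$.

Property (a) is clear.
A word as in (b) has no second occurrence in $\Theta_q$ and no occurrence in a later graph, by construction.
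It has no occurrence in $\Theta_i$ with $i<q$, because its prefix of length $k_i$ has none.
Finally, the conditions imposed at each step are decidable, so each term can be found by exhaustive search.
\end{proof}

We use the following asphericity theorem.
It is due to Ollivier \cite[Theorem~1]{Ollivier} for finite graphs, and in the stated form it is a special case of \cite[Theorem~2.18]{Gruber}.

\begin{theorem}[Ollivier, Gruber]\label{thm:aspherical}
Let $\Theta$ be a graph with a reduced labeling by $S$.
Suppose that whenever two distinct nonbacktracking paths read the same word, each has length less than one sixth of the girth of its component.
Choose a free basis for the fundamental group of each component, and let $\mathcal R$ consist of the words read along the basis loops.
Then the presentation complex of $\langle S\mid\mathcal R\rangle$ is aspherical.
\end{theorem}

Put $A\coloneqq\Z[1/2]$.
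Let $d(q)$ be the exponent of $2$ in $q$.
Each nonnegative integer equals $d(q)$ for infinitely many $q$, and $2^{d(q)}$ divides $n_q$.

\begin{proposition}[Central extension with prescribed holonomy]\label{prop:central}
There is a recursively presented group $H$, generated by $S$ and a central subgroup $\{z^\alpha:\alpha\in A\}$ isomorphic to $A$ through $\alpha\mapsto z^\alpha$, such that
\begin{equation}\label{eq:holonomy}
        \ell(p)=z^{\omega(p)/2^{d(q)}}
        \qquad\text{for every $q$ and every closed path $p$ in $\Theta_q$.}
\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:labeling}, Theorem~\ref{thm:aspherical} applies to $\Theta$.
Let $F$ be the free group on $S$ and $N$ the normal closure of $\mathcal R$.
The universal cover of the presentation complex is contractible, so its boundary map identifies the free $\Z[F/N]$-module on $\mathcal R$ with $N/[N,N]$.
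Taking coinvariants, we see that $N/[F,N]$ is free abelian on $\mathcal R$.
Hence there is a homomorphism $\chi:N\to A$, invariant under conjugation by $F$, with $\chi(\ell(p))=\omega(p)/2^{d(q)}$ for each basis loop $p$ in $\Theta_q$.
The same formula then holds for every closed path.

Let $H$ be the quotient of $F\times A$ by the normal subgroup $\{(w,-\chi(w)):w\in N\}$, and let $z^\alpha$ be the image of $(1,\alpha)$.
Then $A$ embeds in $H$, and \eqref{eq:holonomy} holds.
The relations of $F\times A$ and the relations \eqref{eq:holonomy} form a recursive presentation.
\end{proof}

\section{The realization in a coset graph}

Throughout this section, $\varepsilon\coloneqq1/200$.

\subsection{Expanding the center}

\begin{lemma}\label{lem:endo}
There is a finitely generated, recursively presented group $M\geq H$ with a central subgroup $\{z^\alpha\zeta^{\alpha'}:\alpha,\alpha'\in A\}\cong A\times A$ and an injective endomorphism $\phi$ such that
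\[
        \phi(z^\alpha)=z^{2\alpha}
        \qquad\text{and}\qquad
        \phi(\zeta^\alpha)=\zeta^{\alpha/2}
        \qquad\text{for all }\alpha\in A.
\]
\end{lemma}

\begin{proof}
Let $P$ be Philip Hall's group of upper triangular $3\times3$ matrices over $A$ with diagonal $(1,2^k,1)$, $k\in\Z$.
It is generated by $\diag(1,2,1)$ and the elementary matrices $e_{12}(1)$ and $e_{23}(1)$.
The subgroup $e_{13}(A)$ is central, and conjugation by $\diag(1,1,2)$ is an automorphism $\phi_2$ of $P$ that sends $e_{13}(\alpha)$ to $e_{13}(\alpha/2)$.

Let $H'$ be the quotient of $H\times P$ that identifies $z^\alpha$ with $e_{13}(\alpha)$.
It is finitely generated, it contains $H$, and the elements $z^\alpha$ are central in it.
Let $C$ be the quotient of $\bigoplus_{i\in\Z}H'$ by the central subgroup
\[
        C_0\coloneqq\Bigl\{(z^{\alpha_i})_i:\sum_i\alpha_i=0\Bigr\}.
\]
Put $M_1\coloneqq C\rtimes\langle\sigma\rangle$, where $\sigma$ shifts the coordinates.
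The group $M_1$ is generated by $\sigma$ and the copy of $H'$ in coordinate $0$, and the elements $z^\alpha$ are central in it.

The map $(h_i)_i\mapsto(h_{\lfloor i/2\rfloor})_i$ is an endomorphism of $\bigoplus_iH'$ that intertwines $\sigma$ with $\sigma^2$.
The preimage of $C_0$ under this map is exactly $C_0$, since $A$ is torsion-free.
Together with $\sigma\mapsto\sigma^2$, it therefore defines an injective endomorphism $\phi_1$ of $M_1$, and $\phi_1(z^\alpha)=z^{2\alpha}$.

Take $M\coloneqq M_1\times P$ and $\phi\coloneqq\phi_1\times\phi_2$, and let $\zeta^\alpha$ be $e_{13}(\alpha)$ in the second factor.
Each of these operations preserves recursive presentability.
\end{proof}

The elements $\zeta^\alpha$ serve only to make the final graph unimodular.

\subsection{Two embedding lemmas}

We will need to make a prescribed sequence of elements of $M$ short, with bounds that are fixed before the sequence is chosen.
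Let $F_3$ be the free group on $a,b,t$, and let
\[
        \Delta\coloneqq\mathrm{EL}_3(\Z[F_3])
\]
be the group generated by the elementary $3\times3$ matrices over its group ring.
Ershov and Jaikin-Zapirain \cite{EJ} proved that $\mathrm{EL}_3(R)$ has property (T) for every finitely generated unital ring $R$.
So $\Delta$ has property (T).
It also has solvable word problem.
Fix a finite symmetric generating set $S_\Delta$ of $\Delta$.

For $i\geq1$, put $u_i\coloneqq a^iba^{-i}$, and let $\delta_i$ be the scalar matrix with diagonal entries $tu_it^{-1}u_i^{-1}$.
By Whitehead's lemma, a diagonal matrix whose entries are commutators of units is a product of elementary matrices.
Thus $\delta_i\in\Delta$.

\begin{lemma}\label{lem:envelope}
Let $M$ be a finitely generated, recursively presented group, $Z$ a finitely generated central subgroup, and $(c_i)_{i\geq1}$ a computable sequence in $M$.
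Then there are a finitely generated, recursively presented group $M^*\geq M$, in which $Z$ is central, and a homomorphism $\theta:\Delta\to M^*$ with $\theta(\delta_i)=c_i$ for all $i$.
\end{lemma}

\begin{proof}
We begin with the construction of Higman, Neumann and Neumann \cite{HNN}, carried out over $Z$.
The amalgam $M*_Z(Z\times F(a,b))$ has $Z$ in its center, and it has a retraction onto $F(a,b)$ that kills $M$.
The $u_i$ freely generate a subgroup of $F(a,b)$.
By the retraction, the elements $c_iu_i$ also freely generate a subgroup, which meets $Z$ trivially.
So there is an isomorphism
\[
        \langle Z,u_1,u_2,\dots\rangle\to\langle Z,c_1u_1,c_2u_2,\dots\rangle
\]
that fixes $Z$ pointwise and sends $u_i$ to $c_iu_i$.
Let $J$ be the associated HNN extension, with stable letter $t$.
Then $Z$ is central in $J$, and $c_i=tu_it^{-1}u_i^{-1}$.

Embed $J$ into $\mathrm{GL}_3(\Z[J])$ as scalar matrices.
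The ring homomorphism $\Z[F_3]\to\Z[J]$ induces a homomorphism $\theta:\Delta\to\mathrm{GL}_3(\Z[J])$ with $\theta(\delta_i)=c_i$.
Let $M^*$ be generated by $M$ and $\theta(\Delta)$.
The subgroup $Z$ is central in $M^*$ because it is central in $\Z[J]$.
Since $J$ is recursively presented, the vanishing of an element of $\Z[J]$ is a recursively enumerable condition, and so $M^*$ is recursively presented.
\end{proof}

The second lemma is a central version of Higman's theorem \cite{Higman} that a finitely generated, recursively presented group embeds into a finitely presented one.
It follows from a result of Ould Houcine \cite{OH}.
The case we need has a short proof by Higman's rope trick.

\begin{lemma}\label{lem:higman}
Let $M^*$ be a finitely generated, recursively presented group with a finitely generated central subgroup $Z$.
Then $M^*$ embeds into a finitely presented group $\widehat M$ in which $Z$ is central.
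\end{lemma}

\begin{proof}
Write $M^*=E/N$ with $E$ free of finite rank, and let $B=E*_NE'$ be the double of $E$ along $N$.
By Higman's theorem, $B$ embeds into a finitely presented group $B'$.
Let $\psi:B\to M^*$ be the quotient map on $E$ and trivial on $E'$.
Since $Z$ is central, $(w,y)\mapsto(w,\psi(w)y)$ is an injective homomorphism $B\times Z\to B'\times M^*$.
Let $\widehat M$ be the associated HNN extension of $B'\times M^*$, with stable letter $s$.
Then $Z$ is central in $\widehat M$.

Apart from the relations of $M^*$, finitely many relations suffice to present $\widehat M$.
They are the relations of $B'$, the commutation of the generators of $B'$ with those of $M^*$, and the relations describing conjugation by $s$ on the generators of $B\times Z$.
Let $w\in N$, and write $w_E$, $w_{E'}$, $w_*$ for the corresponding words in the generators of $E$, $E'$, $M^*$.
The finitely many relations imply
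\[
        sw_Es^{-1}=w_Ew_*,\qquad sw_{E'}s^{-1}=w_{E'},\qquad w_E=w_{E'} .
\]
Hence they imply $w_*=1$, so the relations of $M^*$ are redundant.
\end{proof}

\subsection{Uniform connectivity from property (T)}

An \emph{invariant percolation} on $\Delta$ is a $\Delta$-invariant random set of edges of $\Cay(\Delta,S_\Delta)$, which are called \emph{open}.
The first part of the next proof is an argument of Lyons and Schramm \cite[Section~6]{LS}.

\begin{lemma}\label{lem:percolation}
There are $\eta\in(0,\varepsilon]$ and a computable sequence of integers $\rho_i\geq1$ with the following property.
In every invariant percolation on $\Delta$ in which each edge is open with probability at least $1-\eta$, the vertices $1$ and $\delta_i$ are joined by an open path of length at most $\rho_i$ with probability greater than $1-\varepsilon$.
In particular, $\delta_i$ has word length at most $\rho_i$.
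\end{lemma}

\begin{proof}
For an invariant percolation, let $\psi(\delta)$ be the probability that $1$ and $\delta$ are joined by an open path.
The kernel $\psi(\delta^{-1}\delta')$ is an average of indicator functions of equivalence relations, so $\psi$ is a normalized positive definite function.
By property (T), there is a rational $\eta\in(0,\varepsilon]$ such that $\psi\geq1-\eta$ on $S_\Delta$ implies $\psi>1-\varepsilon$ everywhere.

Fix $i$.
Call a random set of edges of the ball of radius $\rho$ about $1$ a \emph{$\rho$-counterexample} if it satisfies three conditions:
each edge is open with probability at least $1-\eta$;
its restrictions to any two sets of edges of the ball that differ by a translation have the same law under that translation;
and $1$ is joined to $\delta_i$ by an open path of length at most $\rho$ with probability at most $1-\varepsilon$.
If $\rho$-counterexamples existed for all $\rho$, a weak limit would be an invariant percolation with marginals at least $1-\eta$ and $\psi(\delta_i)\leq1-\varepsilon$.
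This is impossible.
Let $\rho_i$ be the least $\rho\geq1$ for which there is no $\rho$-counterexample.
The existence of a $\rho$-counterexample is a finite linear feasibility problem with rational coefficients, so $\rho_i$ is computable.
For the last assertion, take all edges to be open.
\end{proof}

\subsection{The graph}

Enumerate $S=\{s_1,\dots,s_{|S|}\}$.
For $j\geq1$, put
\[
        R_j\coloneqq\max\{\rho_i:i\leq j|S|\}
        \qquad\text{and}\qquad
        D_j\coloneqq j^{2R_j},
\]
and let $d_j$ be the least positive integer with
\begin{equation}\label{eq:dj}
        2^{d_j}>3j\,\beta(D_j)^{20}.
\end{equation}
These numbers depend only on $|S|$ and on the sequence $(\rho_i)$.

Take $M$ and $\phi$ from Lemma~\ref{lem:endo}, and let $Z\coloneqq\langle z,\zeta\rangle\cong\Z^2$.
Apply Lemma~\ref{lem:envelope} to the computable sequence
\[
        c_{(j-1)|S|+k}\coloneqq\phi^{d_j}(s_k)\qquad(j\geq1,\ 1\leq k\leq|S|),
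\]
and then apply Lemma~\ref{lem:higman}.
We obtain a finitely presented group $\widehat M\geq M$, in which $Z$ is central, and a homomorphism $\theta:\Delta\to\widehat M$ such that
\begin{equation}\label{eq:short}
        \phi^{d_j}(S)\subseteq\{\theta(\delta_i):\rho_i\leq R_j\}
        \qquad\text{for every }j.
\end{equation}
Finally, form the HNN extension
\[
        \Gamma\coloneqq\bigl\langle\widehat M,\tau\ \big|\ \tau g\tau^{-1}=\phi(g),\ g\in M\bigr\rangle .
\]
It is finitely presented, since $M$ is finitely generated.
The subgroup $Z$ is centralized by $\widehat M$, and
\[
        \tau Z\tau^{-1}=\langle z^2,\zeta^{1/2}\rangle,
        \qquad
        \tau^{-1}Z\tau=\langle z^{1/2},\zeta^2\rangle .
\]
Each of these two groups meets $Z$ in a subgroup of index $2$ in both.
So $Z$ is commensurated in $\Gamma$.

Fix a finite symmetric generating set $\Sigma$ of $\Gamma$ that contains $S$, $\theta(S_\Delta)$, $z$, $\zeta$ and $\tau$.
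Let $\Lambda$ be the coset graph on $\Gamma/Z$, and let $L$ be the closure of the image of $\Gamma$ in $\Aut(\Lambda)$.
By Lemma~\ref{lem:coset}, $L$ is unimodular and compactly presented.

\subsection{Proof of Theorems~\ref{thm:coarse} and~\ref{thm:measured}}

Both theorems follow from one statement about random maps, in which invariance is not assumed.

\begin{proposition}\label{prop:main}
Let $f$ be a random map from $V(\Lambda)$ to a countable group $G$, and let $j\geq1$.
Let $T_1,T_2\subseteq G$ be finite, where $T_1$ is symmetric, contains $1$, and has at most $j^{R_j}$ elements.
Then, for some $\gamma\in\Gamma$ and some $g\in S\cup\phi^{d_j}(S)$, one of the following events has probability less than $1-\varepsilon$:
\begin{enumerate}[label=(\roman*)]
\item the fiber of $f$ containing $\gamma Z$ has at most $j$ elements;
\item $f(\gamma Z)^{-1}f(\gamma gZ)\in T_1$;
\item $f(\gamma\tau^{-d_j}Z)^{-1}f(\gamma Z)\in T_2$.
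\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that all of these events have probability at least $1-\varepsilon$.
Put $d\coloneqq d_j$ and $m\coloneqq2^d$.
Choose $q\geq|T_2|$ with $d(q)=d$, and write $n\coloneqq n_q$.

We first map $\Theta_q$ and its cover to $\Lambda$.
Choose a base vertex in each component of $\Theta_q$.
For $x\in[n]$ and $a\in\Z$, choose a path $p$ in $\Theta_q$ from the base vertex to $x$, and put
\[
        \gamma(x,a)\coloneqq\ell(p)\,z^{(a-\omega(p))/m}\in H .
\]
By \eqref{eq:holonomy}, this does not depend on $p$.
Define
\[
        v(x,a)\coloneqq\gamma(x,a)Z
        \qquad\text{and}\qquad
        r(x)\coloneqq\gamma(x,a)\tau^{-d}Z .
\]
We have $z^{a/m}\in Z$ if and only if $m$ divides $a$, so $v(x,\cdot)$ is a well-defined injective map on $\Z/m\Z$.
The vertex $r(x)$ does not depend on $a$, because $z^{1/m}\tau^{-d}=\tau^{-d}z$.

Let $e$ be an edge of $\Theta_q$ from $x$ to $y$ with label $s$, and put $a'=a+\omega(e)$.
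Then $\gamma(y,a')=\gamma(x,a)s$.
Since $s\tau^{-d}=\tau^{-d}\phi^d(s)$, we obtain
\begin{equation}\label{eq:edges}
        v(y,a')=\gamma(x,a)\,sZ
        \qquad\text{and}\qquad
        r(y)=\gamma(x,a)\tau^{-d}\,\phi^d(s)Z .
\end{equation}

Now put
\[
        h(x,a)\coloneqq f(r(x))^{-1}f(v(x,a)),
\]
and define a random subgraph $W$ of $Y_q[m]$ as follows.
A vertex $(x,a)$ belongs to $W$ if $h(x,a)\in T_2$ and the fiber of $f$ containing $v(x,a)$ has at most $j$ elements.
An edge from $(x,a)$ to $(y,a')$ belongs to $W$ if it lies over $\Theta_q$, its endpoints belong to $W$, and the two increments
\[
        t_1\coloneqq f(r(x))^{-1}f(r(y)),
        \qquad
        t_2\coloneqq f(v(x,a))^{-1}f(v(y,a'))
\]
lie in $T_1$.
By \eqref{eq:edges}, an edge over $\Theta_q$ belongs to $W$ as soon as six events of the forms (i)--(iii) occur.
By Lemma~\ref{lem:labeling}(a), the expected number of edges of $Y_q[m]$ missing from $W$ is therefore at most
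\[
        nm/2+6\varepsilon\cdot40nm<2nm .
\]
Fix a realization of $f$ for which at most $2nm$ edges are missing.

Let $Q$ be the graph on $T_2$ in which distinct elements $u,u'$ are adjacent if $u'\in T_1uT_1$.
It has at most $q$ vertices, and its degrees are less than $|T_1|^2\leq D_j$.
Along an edge of $W$ we have $h(y,a')=t_1^{-1}h(x,a)t_2$, so $h:W\to Q$ is $1$-Lipschitz.
By Proposition~\ref{prop:cover} and \eqref{eq:dj}, for some $x$ there are more than $j$ vertices $(x,a)$ of $W$ with the same value of $h$.
The corresponding vertices $v(x,a)$ of $\Lambda$ are distinct and lie in a single fiber of $f$.
This contradicts the definition of $W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coarse}]
The structural properties of $\Lambda$ were established above.
Suppose that $f$ is a regular map from $\Lambda$ to a locally finite Cayley graph of a group $G$.
Choose a finite symmetric set $T\subseteq G$ that contains $1$ and all increments of $f$ along edges.
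Choose $j\geq|T|$ such that every fiber of $f$ has at most $j$ elements.
Put $T_1\coloneqq T^{R_j}$ and $T_2\coloneqq T^{d_j}$.

By \eqref{eq:short} and Lemma~\ref{lem:percolation}, each element of $S\cup\phi^{d_j}(S)$ has $\Sigma$-length at most $R_j$.
Also $\tau^{d_j}$ has $\Sigma$-length at most $d_j$.
So, regarding $f$ as a constant random map, all events in Proposition~\ref{prop:main} have probability $1$.
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:measured}]
Suppose that $f$ is a $\Gamma$-invariant random map with finite fibers from $V(\Lambda)$ to a countable group $G$.
Choose a finite symmetric set $T\subseteq G$ containing $1$ such that
\[
        \Prob\bigl[f(Z)^{-1}f(gZ)\in T\bigr]\geq1-\eta
        \qquad\text{for every }g\in\Sigma .
\]
Declare an edge $\{\delta,\delta'\}$ of $\Cay(\Delta,S_\Delta)$ open if $f(\theta(\delta)Z)^{-1}f(\theta(\delta')Z)\in T$.
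This is an invariant percolation in which each edge is open with probability at least $1-\eta$.
By Lemma~\ref{lem:percolation},
\begin{equation}\label{eq:tight}
        \Prob\bigl[f(Z)^{-1}f(\theta(\delta_i)Z)\in T^{\rho_i}\bigr]\geq1-\varepsilon
        \qquad\text{for every }i.
\end{equation}

Choose $j\geq|T|$ such that the fiber containing $Z$ has at most $j$ elements with probability at least $1-\varepsilon$.
Put $T_1\coloneqq T^{R_j}$, and choose a finite set $T_2$ that contains $f(\tau^{-d_j}Z)^{-1}f(Z)$ with probability at least $1-\varepsilon$.
By \eqref{eq:short}, \eqref{eq:tight} and $\eta\leq\varepsilon$, all events in Proposition~\ref{prop:main} with $\gamma=1$ have probability at least $1-\varepsilon$.
By invariance, the same holds for every $\gamma$.
This is a contradiction.
\end{proof}

\section{Consequences}\label{sec:consequences}

\subsection{Proof of Corollaries~\ref{cor:group} and~\ref{cor:lattice}}

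We keep the notation $\Gamma$, $\Lambda$ and $L$, and identify $V(\Lambda)$ with $L/U$, where $U$ is the stabilizer of the vertex $Z$.

\begin{proof}[Proof of Corollary~\ref{cor:group}]
We have seen that $L$ is unimodular and compactly presented.
It is coarsely equivalent to $\Lambda$.
A coarse embedding of $L$ into a countable group would thus give a regular map from $\Lambda$ to a locally finite Cayley graph, contrary to Theorem~\ref{thm:coarse}.
This proves (a).

For (b), suppose that $\Omega$ exhibits $L$ as a measure subgroup of a countable group $G$.
Write the action of $G$ on the left and that of $L$ on the right.
Let $E$ be a fundamental domain for $G$, and let $\mu$ be the Haar measure on $L$ with $\mu(U)=1$.
For $\xi\in\Omega$, $xU\in L/U$ and $g\in G$, put
\[
        p_\xi(xU,g)\coloneqq\mu\{y\in xU:\xi y\in gE\}.
\]
For almost every $\xi$, each $p_\xi(xU,\cdot)$ is a probability vector on $G$.
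Let $w_\xi(xU)>0$ be its largest entry.
Choose $g_\xi(xU)$ uniformly at random among the finitely many elements at which the maximum is attained, independently for different cosets.
Define
\[
        f_\xi(xU)\coloneqq\bigl(g_\xi(xU),\lceil1/w_\xi(xU)\rceil\bigr)\in G\times\Z .
\]
Each set $gE$ has finite measure, and $\Omega$ is a product with $(L,\mu)$.
By Fubini's theorem, for almost every $\xi$ and every $g$,
\[
        \sum_{xU}p_\xi(xU,g)=\mu\{y\in L:\xi y\in gE\}<\infty .
\]
Every coset in $f_\xi^{-1}(g,k)$ contributes at least $1/k$ to this sum.
So $f_\xi$ has finite fibers.

Replacing $\xi$ by $g\xi$ changes the law of $f_\xi$ by left multiplication with $(g,0)$.
Replacing $\xi$ by $\xi y$ changes it by precomposition with $y$.
The space $G\backslash\Omega\cong E$ carries an $L$-invariant probability measure.
Averaging over this measure gives an $L$-invariant, and hence $\Gamma$-invariant, random map with finite fibers from $V(\Lambda)$ to $G\times\Z$.
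This contradicts Theorem~\ref{thm:measured}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lattice}]
Suppose that $L$ is a closed subgroup of a locally compact second countable group $L'$ with a lattice $G$.
Then $G$ is countable and $L'$ is unimodular.
Let $G$ and $L$ act on $(L',\mathrm{Haar})$ by left and right multiplication.
The action of $G$ has a fundamental domain of finite positive measure.
Since $L$ and $L'$ are unimodular, $L'/L$ has an invariant measure, and a Borel section identifies $L'$ with the measure space $(L'/L)\times L$.
So $L$ is a measure subgroup of $G$, contrary to Corollary~\ref{cor:group}(b).
\end{proof}

\subsection{Counting is not the only obstruction}

Since $\Lambda$ is vertex-transitive, it has at most exponentially many isomorphism classes of connected subgraphs of each size.
The same is true of the connected graphs that admit a regular map into $\Lambda$ with given constants \cite[Lemma~3.2]{TD}.
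Theorem~\ref{thm:coarse} shows that these bounds, which are necessary for embedding a graph into a finitely generated group, are not sufficient.
The failure is already visible on finite subgraphs.

\begin{proposition}
For every $k$, some finite connected subgraph of $\Lambda$ is not isomorphic to a subgraph of any Cayley graph of degree at most $k$.
\end{proposition}

\begin{proof}
Otherwise, each ball about a fixed vertex of $\Lambda$ has an injective map to some group with at most $k$ different increments along edges.
An ultraproduct of these maps is an injective map from $\Lambda$ to a group, again with at most $k$ different increments along edges.
A translate of it is a regular map into a locally finite Cayley graph of the subgroup that these increments generate.
This contradicts Theorem~\ref{thm:coarse}.
\end{proof}

We do not know whether the group in Corollary~\ref{cor:group}(a) can be chosen to be amenable.

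\end{document}
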